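# The convexity problem for Chebyshev sets beyond Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every infinite-dimensional strictly convex reflexive Banach space contains a nonconvex Chebyshev set. Consequently, the Chebyshev sets of a Banach space are exactly its nonempty closed convex sets if and only if the space is finite-dimensional, smooth and strictly convex. Strict convexity cannot be dropped: ℓ₂ has uniformly smooth norms, arbitrarily close to the usual one, for which every Chebyshev set is convex. We also answer the farthest point problem negatively in ℓ_p and L_p for 2 < p < ∞.

## 1. Introduction

All spaces are real, and $B_X$ is the closed unit ball of $X$. A set $C\subset X$ is *Chebyshev* if every point of $X$ has exactly one nearest point in $C$.

### Known results

Two facts are classical.

**(I)** Every nonempty closed convex subset of a Banach space is Chebyshev if and only if the space is reflexive and strictly convex [10, §5.1].

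**(II)** In a finite-dimensional strictly convex space, every Chebyshev set is convex if and only if the norm is smooth (see [3, 9]).

Efimov and Stechkin [7] and Klee [9] asked what remains of (II) in infinite dimensions. The known positive results impose extra conditions on the set. For instance, Vlasov proved convexity when $X^*$ is strictly convex and the metric projection is continuous; see [3]. Johnson [8] found a nonconvex Chebyshev set in an incomplete inner product space.

The strongest negative result is the December 2026 preprint [12]: every infinite-dimensional Hilbert space contains a nonconvex Chebyshev set. Such a set can be pulled back to any strictly convex reflexive space with an isometric infinite-dimensional Hilbert quotient, such as $L_p[0,1]$ for $1<p<\infty$. This does not reach $\ell_p$ for $p\ne2$, and it leaves two questions which, to my knowledge, were open.

1. Is there an infinite-dimensional Banach space whose Chebyshev sets are exactly its nonempty closed convex sets?
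2. Is there an infinite-dimensional Banach space in which every Chebyshev set is convex?

### New results

The answers are no and yes, respectively.

**Theorem A.** *Every infinite-dimensional strictly convex reflexive space $X$ contains a nonconvex Chebyshev set with convex complement. If $X$ is separable and $\varepsilon>0$, the complement can be chosen to lie between the open balls of radii $1$ and $1+\varepsilon$ about $0$.*

Together with (I) and (II), this gives a complete characterization.

**Corollary B.** *The Chebyshev subsets of a Banach space are exactly its nonempty closed convex subsets if and only if the space is finite-dimensional, smooth and strictly convex.*

**Theorem C.** *For every $\varepsilon>0$ there is a uniformly smooth norm on $\ell_2$, with $\|x\|\le\|x\|_2\le(1+\varepsilon)\|x\|$, for which every Chebyshev set is convex.*

A bounded set is *uniquely remotal* if every point of the space has exactly one farthest point in it. The farthest point problem asks whether such a set must be a singleton. In Hilbert space a negative answer follows from [12] by Ficken's inversion argument [1, 9], which relies on the inner product. Our method gives more.

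**Theorem D.** *Let $X$ be a separable, infinite-dimensional, strictly convex Banach space such that, for some $\kappa$,*
$$\|x+y\|+\|x-y\|\le2+\kappa\|y\|^2\qquad(\|x\|=1,\ y\in X).\tag{1}$$
*For every $\varepsilon>0$ there is a closed convex uniquely remotal set $A$ with $B_X\subset A\subset(1+\varepsilon)B_X$.*

Theorem D applies to $\ell_p$, $L_p[0,1]$ and the Schatten classes $S_p$ for $2\le p<\infty$ [4]. It does not cover $1<p<2$.

### Method

We start from the central idea of Carlsson [6]: add a quadratic, pass to convex conjugates, and study the segments on which the resulting envelope is affine. Carlsson, using a theorem of Brøndsted, shows that such segments exist wherever the envelope lies below the function. We *prescribe* these segments (Theorem 1), which gives Theorems A and D.

The envelope in Lemma 2 is the extension formula of Azagra, Le Gruyer and Mudarra [2]. Theorem C uses a quadratic convexification of the squared distance, which goes back to Asplund [1], and a decomposition of the nondifferentiability set as in Zajíček [13]. No result of [12] is used.

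## 2. Preliminaries

Let $H$ be a separable infinite-dimensional Hilbert space with norm $|\cdot|$. Let $\mathcal C_L$ be the class of differentiable convex functions on $H$ with $L$-Lipschitz gradient. A function $\psi$ is *$a$-strongly convex* if $\psi-\frac a2|\cdot|^2$ is convex. Put
$$D_\Psi(q,p)=\Psi(q)-\Psi(p)-\langle\nabla\Psi(p),q-p\rangle .$$

We use the following standard facts [5, Chapters 16 and 18].

- A continuous convex $\Psi$ belongs to $\mathcal C_L$ if and only if $\frac L2|\cdot|^2-\Psi$ is convex.
- The members of $\mathcal C_L$ are exactly the conjugates of the proper, lower semicontinuous, $1/L$-strongly convex functions.
- If $\Psi\in\mathcal C_L$ and $\psi=\Psi^*$, then $x=\nabla\Psi(p)$ if and only if $p\in\partial\psi(x)$. In that case, for all $y$ and $q$,
$$\psi(y)\ge\psi(x)+\langle p,y-x\rangle+\frac{|y-x|^2}{2L},\qquad D_\Psi(q,p)\ge\frac{|\nabla\Psi(q)-x|^2}{2L}.\tag{2}$$

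The *face* of $\Psi$ at $p$ is
$$F_\Psi(p)=\{q:\nabla\Psi(q)=\nabla\Psi(p)\}=\{q:D_\Psi(q,p)=0\}=\partial\psi(\nabla\Psi(p)).$$
It is also the set of $q$ such that $\Psi$ is affine on $[p,q]$. The faces are closed convex sets that partition $H$. The face of a sum is the intersection of the faces of the summands.

Two functions *agree on* a set if they have the same values and gradients there. Segments may be degenerate.

## 3. Prescribing the affine segments

Fix a compact, convex, symmetric set $B\subset H$ whose linear span $E$ is dense. Let $\mu$ be the norm on $E$ with unit ball $B$, and let $S=\{\mu=1\}$. All topological notions in this section refer to $H$.

**Theorem 1.** *There are $L>0$ and $\Psi\in\mathcal C_L$ such that, for every $p\in B\setminus S$, the set $F_\Psi(p)\cap B$ is a segment containing exactly one point of $S$.*

The proof alternates two operations. Lemma 4 makes a function affine along whole chords of $B$. Lemma 2 then lets us cut off one end of each chord.

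### 3.1. Trimming faces

**Lemma 2.** *Let $\Psi\in\mathcal C_L$, and let $Z$ be a nonempty compact set whose intersection with each face of $\Psi$ is convex. There is $\Phi\in\mathcal C_{3L}$ agreeing with $\Psi$ on $Z$ such that*
$$F_\Phi(p)=F_\Psi(p)\cap Z\quad(p\in Z),\qquad F_\Phi(p)=\{p\}\quad(p\notin Z).$$

*Proof.* Put $\psi=\Psi^*$ and $\Sigma=\nabla\Psi(Z)$. Define
$$Q_p(y)=\langle p,y\rangle-\Psi(p)+\frac{|y-\nabla\Psi(p)|^2}{4L},\qquad u=\max_{p\in Z}Q_p .$$
The function $u$ is continuous and $1/(2L)$-strongly convex. Its conjugate is the closed convex envelope of
$$q\mapsto\min_{p\in Z}\big(\Psi(p)+\langle\nabla\Psi(p),q-p\rangle+L|q-p|^2\big).$$

By (2), $Q_p(y)\le\psi(y)-|y-\nabla\Psi(p)|^2/(4L)$, with equality at $y=\nabla\Psi(p)$. So for $y\in\Sigma$ we have $u(y)=\psi(y)$, and the maximizing indices form the compact convex set $Z_y=Z\cap\partial\psi(y)$. We claim that
$$\partial u(y)=Z_y\qquad(y\in\Sigma).\tag{3}$$

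The inclusion $\supset$ is clear. For the converse, fix $h$, let $t_j\downarrow0$, and choose maximizing indices $p_j$ at $y+t_jh$. Along a subsequence $p_j\to p\in Z_y$, and
$$\frac{u(y+t_jh)-u(y)}{t_j}\le\frac{Q_{p_j}(y+t_jh)-Q_{p_j}(y)}{t_j}\longrightarrow\langle p,h\rangle .$$
Thus $u'(y;h)\le\max_{p\in Z_y}\langle p,h\rangle$, which proves (3).

Let $\mathcal A$ be the set of functions in $\mathcal C_{3L}$ that agree with $\Psi$ on $Z$. Fix $m\notin Z$. By (3), the point $x=\nabla u^*(m)$ is not in $\Sigma$. Choose $0<\delta<\operatorname{dist}(x,\Sigma)^2/(12L)$ and put
$$Q(y)=u(x)+\delta+\langle m,y-x\rangle+\frac{|y-x|^2}{6L}.$$
Strong convexity of $u$ gives $Q<u$ on $\Sigma$. Hence $\max(u,Q)$ equals $u$ near $\Sigma$ and equals $Q$ near $x$. Its conjugate $U_m$ therefore belongs to $\mathcal A$, and $F_{U_m}(m)=\{m\}$.

The family $\mathcal A$ is uniformly bounded and equi-Lipschitz on bounded sets. Since $H$ is separable, $\mathcal A$ contains a sequence $(\Phi_j)_{j\ge1}$ that is dense for pointwise convergence. Put $\Phi=\sum_j2^{-j}\Phi_j\in\mathcal A$.

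If $\Phi$ is affine on a segment, so is each $\Phi_j$, and hence so is every member of $\mathcal A$. Using $U_m$, we get $F_\Phi(m)=\{m\}$ for $m\notin Z$. Faces of points of $Z$ therefore lie in $Z$, where $\nabla\Phi=\nabla\Psi$. ∎

### 3.2. Creating chords

**Lemma 3.** *Let $\Sigma,K\subset H$ be nonempty compact sets and let $0<\sigma<1$.*

*(a) There is a $C^2$ function $\rho:H\to[0,1]$ with zero set $\Sigma$ such that $\nabla\rho(x)\in E$, $|\nabla\rho(x)|\le1$ and $\|\nabla^2\rho(x)\|\le1$ for all $x$.*

*(b) There is a $C^2$ curve $\gamma:\mathbb R\to H$, vanishing on $(-\infty,0]$, with $|\gamma|,|\gamma'|,|\gamma''|\le\sigma$, such that for $0<s\le1$ and $z\in K$,*
$$\gamma(s)\in E\setminus\{0\},\qquad|\langle\gamma(s),z\rangle|\le\sigma|\gamma(s)|^2,\qquad|\langle\gamma'(s),z\rangle|\le\sigma|\gamma(s)|^2 .$$

*Proof.* Choose an orthonormal basis of $H$ contained in $E$. Let $P_n$ be the projection onto the span of its first $n$ vectors. Then $P_n\to I$ uniformly on compact sets.

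(a) If $y\notin\Sigma$, then $P_ny\notin P_n\Sigma$ for some $n$. Compose $P_n$ with a nonnegative smooth compactly supported function on $P_nH$ that is positive at $P_ny$ and zero on $P_n\Sigma$.

By separability, there is a sequence $(\rho_j)_{j\ge1}$ of such functions whose positivity sets cover $H\setminus\Sigma$. Rescale so that $\rho_j$, $|\nabla\rho_j|$, $\|\nabla^2\rho_j\|$ and $\mu(\nabla\rho_j)$ are at most $2^{-j}$. Then $\rho=\sum_j\rho_j$ works. Its gradient lies in $B$ because $B$ is closed and convex.

(b) For $k\ge0$ choose a smooth $\chi_k\ge0$ that is positive exactly on $I_k=(2^{-k-1},2^{-k+1})$, with $\sum_k\|\chi_k\|_{C^2}\le\sigma$. Let $m_k>0$ be the minimum of $\sum_j\chi_j^2$ on $\overline{I_k}\cap(0,1]$.

Choose distinct basis vectors $u_k$ with $|\langle u_k,z\rangle|\le m_k$ for $z\in K$, and put $\gamma=\sum_k\chi_ku_k$. For $s\in(0,1]$, only the finitely many $k$ with $s\in I_k$ contribute to $\gamma(s)$ and $\gamma'(s)$. For these $k$ we have $m_k\le|\gamma(s)|^2$. The assertions follow. ∎

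**Lemma 4.** *Let $\Psi\in\mathcal C_L$ and $0<t<1$. Let $Z\subset B$ be a nonempty compact set containing every face of $\Psi$ that has more than one point. There are $\Theta\in\mathcal C_{L+2t}$ and a continuous map $v:B\setminus Z\to E\setminus\{0\}$ such that:*

*(i) $\Theta$ agrees with $\Psi$ on $Z$, and $F_\Theta(p)=F_\Psi(p)$ for $p\in Z$;*

*(ii) $F_\Theta(p)\cap B=(p+\mathbb Rv(p))\cap B$ for $p\in B\setminus Z$, and $v$ is constant on this set;*

*(iii) $D_\Theta(q,p)\ge(1-t)D_\Psi(q,p)$ for $p\in Z$ and $q\in B$.*

*Proof.* **Step 1: setup.** Put
$$\tilde\Psi=\Psi+\tfrac t2\operatorname{dist}(\cdot,B)^2,\qquad\Lambda=L+t,\qquad\psi=\tilde\Psi^* .$$
Then $\tilde\Psi\in\mathcal C_\Lambda$. It agrees with $\Psi$ on $B$ and has the same faces as $\Psi$. If $P_B$ is the metric projection onto $B$, then for $p\in B$ and $q\in H$,
$$\langle\nabla\tilde\Psi(q)-\nabla\tilde\Psi(p),q-p\rangle\ge t\langle q-P_Bq,q-p\rangle\ge t\operatorname{dist}(q,B)^2.\tag{4}$$

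Let $\Sigma=\nabla\Psi(Z)$, $K=B\cup\nabla\Psi(B)$ and $M=1+\max_{z\in K}|z|$. Let $\Omega$ be the closed ball of radius $M$ about $0$. Write $c=1+2\Lambda$ and $\beta=2\sigma(1+M)$, where $\sigma\in(0,1/8]$ is so small that
$$c\sigma\le\tfrac14,\quad(2c\Lambda+1)\sigma<\tfrac t4,\quad2\Lambda M\sigma<1,\quad\beta L\le t,\quad\tfrac1\Lambda-\beta\ge\tfrac1{L+2t}.$$

Take $\rho$ and $\gamma$ from Lemma 3 and define $N(x)=\langle\gamma(\rho(x)),x\rangle$. Then
$$\nabla N(x)=\gamma(\rho(x))+\langle\gamma'(\rho(x)),x\rangle\nabla\rho(x)\in E .$$
Both $N$ and $\nabla N$ vanish on $\Sigma$. On $\Omega$ we have $|N|\le\sigma M$ and, differentiating once more, $\|\nabla^2N\|\le\beta$.

**Step 2: a sign estimate.** We claim that
$$x\notin\Sigma,\quad q\in\partial\psi(x),\quad\lambda=\pm1,\quad q+\lambda\nabla N(x)\in B\quad\Longrightarrow\quad\lambda N(x)<0.\tag{5}$$

Write $w=\gamma(\rho(x))\ne0$, $v=\nabla N(x)$, $p=q+\lambda v$ and $x_0=\nabla\tilde\Psi(p)\in K$. Since $x=\nabla\tilde\Psi(q)$, we have $|x-x_0|\le\Lambda|v|$. By Lemma 3 and $|w|\le1$,
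$$|v-w|\le|\langle\gamma'(\rho(x)),x_0\rangle|+\sigma|x-x_0|\le\sigma|w|+\sigma\Lambda|v| .$$
Hence $|v|\le2|w|$ and $|v-w|\le c\sigma|w|\le|w|/4$. For $z\in B$,
$$|\langle q-z,w\rangle|\ge\langle v,w\rangle-|\langle p,w\rangle|-|\langle z,w\rangle|\ge(\tfrac34-2\sigma)|w|^2\ge\tfrac12|w|^2 .$$
So $\operatorname{dist}(q,B)\ge|w|/2$, and (4) gives $\lambda\langle v,x-x_0\rangle\le-t|w|^2/4$. Therefore
$$\begin{aligned}\lambda N(x)&=\lambda\langle v,x-x_0\rangle+\lambda\langle w-v,x-x_0\rangle+\lambda\langle w,x_0\rangle\\&\le\big(-\tfrac t4+2c\Lambda\sigma+\sigma\big)|w|^2<0 .\end{aligned}$$

**Step 3: the new function.** Let $\theta=\psi+|N|$ on $\Omega$ and $\theta=+\infty$ elsewhere. The functions $\pm N+\frac\beta2|\cdot|^2$ are convex on $\Omega$, and so is their maximum. Thus $\theta$ is proper, lower semicontinuous and $(1/\Lambda-\beta)$-strongly convex. Put $\Theta=\theta^*\in\mathcal C_{L+2t}$.

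Apply the subdifferential sum rule to this maximum and the convex function $\psi-\frac\beta2|\cdot|^2$. The rule applies because $\operatorname{dom}\psi$ meets $\operatorname{int}\Omega$. It gives
$$\partial\theta(x)=\partial\psi(x)+\operatorname{Sgn}(N(x))\,\nabla N(x)\qquad(x\in\operatorname{int}\Omega),\tag{6}$$
where $\operatorname{Sgn}$ is the sign function with $\operatorname{Sgn}0=[-1,1]$. In particular $\theta=\psi$ and $\partial\theta=\partial\psi$ on $\Sigma$. This proves (i).

Let $p\in B\setminus Z$, $x=\nabla\Theta(p)$ and $x_0=\nabla\Psi(p)$. By (i), $x\notin\Sigma$. Since $x$ minimizes $\theta-\langle p,\cdot\rangle$, inequality (2) gives
$$\frac{|x-x_0|^2}{2\Lambda}\le|N(x_0)|\le\sigma M .$$
Hence $|x-x_0|<1$ and $x\in\operatorname{int}\Omega$.

By (6), $\partial\psi(x)$ is nonempty. It is a face of $\tilde\Psi$ disjoint from $Z$, so it is a single point $q$. If $N(x)\ne0$, then (6) contradicts (5). Thus $N(x)=0$ and
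$$F_\Theta(p)=[\,q-\nabla N(x),\ q+\nabla N(x)\,].$$
By (5), neither endpoint lies in $B$. As the segment contains $p\in B$, it is nondegenerate and contains the whole intersection of its line with $B$. So (ii) holds with $v(p)=\nabla N(\nabla\Theta(p))$.

Finally, let $p\in Z$, $q\in B$ and $y=\nabla\Psi(q)$. Then $\Theta(q)\ge\langle q,y\rangle-\theta(y)=\Psi(q)-|N(y)|$. By Taylor's formula and (2),
$$|N(y)|\le\tfrac\beta2|y-\nabla\Psi(p)|^2\le\beta L\,D_\Psi(q,p)\le t\,D_\Psi(q,p).$$
Together with (i), this proves (iii). ∎

### 3.3. Proof of Theorem 1

Put $t_n=2^{-n}$. We construct $\Psi_n\in\mathcal C_{L_n}$ and nonempty compact sets $Z_n\subset B$ with the following properties, the last two for $n\ge1$.

- **(P1)** The face of $\Psi_n$ at a point outside $Z_n$ is a singleton. The face at a point of $Z_n$ is a segment in $Z_n$ containing exactly one point of $S$.
- **(P2)** $Z_n\supset Z_{n-1}\cup(1-t_n)B$, and $\Psi_n$ agrees with $\Psi_{n-1}$ on $Z_{n-1}$.
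- **(P3)** $D_{\Psi_n}(q,p)\ge(1-t_n)^2D_{\Psi_{n-1}}(q,p)$ for $p\in Z_{n-1}$ and $q\in B$.

Start with $e\in S$, $Z_0=\{e\}$, $\Psi_0=\frac12|\cdot-e|^2$ and $L_0=1$.

For the inductive step, apply Lemma 4 to $\Psi_{n-1}$, $Z_{n-1}$ and $t_n$, obtaining $\Theta$ and $v$. With $r=1-t_n$, put
$$Z_n=Z_{n-1}\cup\big(B\cap\{p+sv(p):p\in rB\setminus Z_{n-1},\ s\ge0\}\big).$$

*The set $Z_n$ is compact.* Suppose that points $p_j+s_jv(p_j)$ of the second set converge to $q$. We may assume $p_j\to p\in rB$. If $p\notin Z_{n-1}$, then $v(p_j)\to v(p)\ne0$, so $(s_j)$ is bounded and $q\in Z_n$. If $p\in Z_{n-1}$, then (ii) and continuity of $\nabla\Theta$ give $q\in F_\Theta(p)\subset Z_{n-1}$.

*Each face $F$ of $\Theta$ that meets $Z_n$ does so in a segment with exactly one point in $S$.* If $F$ meets $Z_{n-1}$, this follows from (i) and (P1).

Otherwise $F\cap B$ is a chord that meets $rB$ and is oriented by the constant vector $v$. Then $F\cap Z_n=[a,b]$, where $a$ is the first point of the chord in $rB$ and $b$ is the last point of the chord. Since $v\in E$, we have $\mu(b)=1$. Since $\mu(a)<1$, convexity gives $\mu<1$ on $[a,b)$.

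We may therefore apply Lemma 2 to $\Theta$ and $Z_n$, obtaining $\Phi$. The function $\Psi_n=(1-t_n)\Theta+t_n\Phi$ has the same faces as $\Phi$ and satisfies (P1)–(P3). We can take
$$L_n=(1+2t_n)(L_{n-1}+2t_n)\le(1+2t_n)^2L_{n-1},$$
so $L=\sup_nL_n<\infty$.

All the $\Psi_n$ agree at $e$, so they are uniformly bounded and equi-Lipschitz on bounded sets. A subsequence converges pointwise to a continuous convex function $\Psi$. The function $\frac L2|\cdot|^2-\Psi$ is convex, so $\Psi\in\mathcal C_L$.

Passing to the limit in the subgradient inequality shows that $\Psi$ agrees with $\Psi_n$ on $Z_n$. With $c_0=\prod_{n\ge1}(1-t_n)^2>0$, property (P3) gives
$$D_\Psi(q,p)\ge c_0D_{\Psi_n}(q,p)\qquad(p\in Z_n,\ q\in B).$$
These two facts imply $F_\Psi(p)\cap B=F_{\Psi_n}(p)$ for $p\in Z_n$. By (P2), every point of $B\setminus S$ lies in some $Z_n$. ∎

## 4. Proofs of Theorems A and D

Let $X$ be infinite-dimensional, strictly convex and reflexive. Each norm-one functional then attains its norm at exactly one unit vector. Fix a closed separable infinite-dimensional subspace $Y\subset X^*$, taking $Y=X^*$ if $X$ is separable.

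There is a compact injective operator $T:H\to Y^*$ with dense range and $\|T\|\le1$. To obtain it, take $(y_n)$ dense in $B_{Y^*}$, consider $h\mapsto\sum_n2^{-n}h_ny_n$ on $\ell_2$, and restrict to the orthogonal complement of the kernel. The adjoint $J=T^*:Y\to H$ is also compact and injective with dense range.

Apply Theorem 1 to the compact set $B=J(B_Y)$, for which $\mu(Jb)=\|b\|$. Normalize so that $\Psi(0)=0$. Define
$$\varphi(x)=\max_{b\in B_Y}\big(b(x)-\Psi(Jb)\big)\qquad(x\in X).\tag{7}$$
The maximum exists by weak compactness. The function $\varphi$ is convex and 1-Lipschitz. By Fenchel duality, $\partial\varphi(x)$ is the set of maximizers in (7). With $m=\max_B|\Psi|$,
$$\Big|\varphi(x)-\max_{b\in B_Y}b(x)\Big|\le m.\tag{8}$$

**Lemma 5.** *For every $x\in X$, the set $\partial\varphi(x)$ contains a functional of norm one. All such functionals attain their norm at the same unit vector $\nu(x)$.*

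*Proof.* Suppose some $b\in\partial\varphi(x)$ has $\|b\|<1$. Then $b'(x)=\langle\nabla\Psi(Jb),Jb'\rangle$ for all $b'\in Y$. So the objective in (7) at $b$ exceeds its value at $b'$ by $D_\Psi(Jb',Jb)$. Hence $J(\partial\varphi(x))=F_\Psi(Jb)\cap B$, which contains exactly one point of $S$.

Otherwise the convex set $\partial\varphi(x)$ lies in the unit sphere. The midpoint of any two of its elements attains its norm at some unit vector, and both elements must attain their norm there. ∎

**Proof of Theorem A.** Let $R>m$ and $C=\{\varphi\ge R\}$. The complement of $C$ is convex. By (8), $C$ contains a pair of opposite points but not $0$, so $C$ is not convex.

Let $x\notin C$ and $d=R-\varphi(x)>0$. Since $\varphi$ is 1-Lipschitz, $\|c-x\|\ge d$ for all $c\in C$. Lemma 5 gives $\varphi(x+d\nu(x))\ge R$, so $x+d\nu(x)$ is a nearest point.

Let $c$ be any nearest point, and take $b\in\partial\varphi(c)$. Then
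$$d\le\varphi(c)-\varphi(x)\le b(c-x)\le d .$$
Equality throughout shows that $b\in\partial\varphi(x)$, that $\|b\|=1$, and that $b$ attains its norm at $(c-x)/d$. Hence $c=x+d\nu(x)$, and $C$ is Chebyshev.

If $Y=X^*$, then (8) places $X\setminus C$ between the open balls of radii $R-m$ and $R+m$. Take $R$ large and rescale. ∎

**Proof of Theorem D.** By (1), $X$ is uniformly smooth and hence reflexive. Use the construction above with $Y=X^*$, so that $T:H\to X$. Put $\psi=\Psi^*$, and note that $\psi\ge-\Psi(0)=0$. For $R>\max(m,2\kappa L)$ let
$$A=\{a\in X:\|z-a\|\le R+\varphi(z)\text{ for all }z\in X\}.$$
This set is closed and convex. By (8), $(R-m)B_X\subset A\subset(R+m)B_X$.

If $b\in\partial\varphi(x)$ and $h=\nabla\Psi(Jb)$, first-order optimality in (7) gives $b(x-Th)=\|x-Th\|$. Therefore
$$\varphi(x)=\|x-Th\|+\psi(h).\tag{9}$$
Fix $x$, choose such a $b$ of norm one, and write $\nu=\nu(x)$. Then $x-Th=\|x-Th\|\nu$. With $s=R+\psi(h)\ge R$, define
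$$a(x)=x-(R+\varphi(x))\nu=Th-s\nu .$$

We show that $a(x)\in A$. From (1) and $\|\nu-y/s\|\ge1-b(y)/s$ we get
$$\|s\nu+y\|\le s+b(y)+\kappa\|y\|^2/s .$$
Given $z\in X$, use (9) to write $\varphi(z)=\|z-Th'\|+\psi(h')$. Then, by (2),
$$\begin{aligned}\|z-a(x)\|&\le\|z-Th'\|+\|s\nu+T(h'-h)\|\\&\le\|z-Th'\|+R+\psi(h)+\langle Jb,h'-h\rangle+\frac{|h'-h|^2}{2L}\\&\le R+\varphi(z).\end{aligned}$$
So $a(x)\in A$. It is a farthest point from $x$, at distance $R+\varphi(x)$.

Let $a\in A$ be any farthest point from $x$. Let $b'$ be a norm-one functional with $b'(x-a)=\|x-a\|$. For all $z$,
$$R+\varphi(z)\ge b'(z-a)=R+\varphi(x)+b'(z-x).$$
Thus $b'\in\partial\varphi(x)$, and Lemma 5 gives $a=a(x)$. Take $R$ large and rescale. ∎

## 5. Proof of Theorem C

We use two standard theorems about a continuous convex function on an open convex subset of a separable Hilbert space [11, Chapters 1–3].

- It is Fréchet differentiable on a dense $G_\delta$ set.
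- At a point of Fréchet differentiability, its $\delta$-subgradients converge in norm to the gradient as $\delta\to0$ (Šmulyan's lemma).

### 5.1. The norm

Work in $H=\ell_2(\mathbb N\times\mathbb N)$, with $\mathbb N=\{1,2,\dots\}$, and assume $\varepsilon\le1$. Choose nonzero finitely supported vectors $v_n$ whose directions are dense in the unit sphere. Scale them so that $|v_n|\le\varepsilon2^{-n-1}$ and $|v_n(i,k)|\le2^{-n}4^{-k}$. Put $\eta_n=|v_n|/n$ and
$$w_n(i,k)=v_n(i,k)+\eta_n2^{-k}\mathbf 1_{\{i=n\}},\qquad Z=\Big\{\sum_na_nw_n:|a_n|\le1\Big\}.$$
The directions of the $w_n$ are dense, and $\sum_n|w_n|\le\varepsilon$.

If $\zeta=\sum_na_nw_n\in Z$, then $\lim_k2^k\zeta(n,k)=a_n\eta_n$. So the coefficients are unique. By compactness of $[-1,1]^{\mathbb N}$, the set $Z$ is compact and each coefficient is a continuous function of $\zeta$.

Let $\|\cdot\|$ be the norm with unit ball $B_H+Z$. Then $\|x\|\le|x|\le(1+\varepsilon)\|x\|$, and the dual norm is
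$$\|b\|_*=|b|+\sum_n|\langle b,w_n\rangle| .\tag{10}$$

A vector $x$ with $\|x\|=1$ has Euclidean distance $1$ from $Z$. It therefore has a unique decomposition
$$x=\nu+\zeta,\qquad|\nu|=1,\qquad\zeta=\sum_na_n(x)w_n\in Z,\tag{11}$$
in which $\zeta$ is the Euclidean projection of $x$ onto $Z$. Each $a_n$ is continuous. Since $\zeta$ maximizes $\langle\nu,\cdot\rangle$ on $Z$,
$$\langle\nu,w_n\rangle\ne0\quad\Longrightarrow\quad a_n(x)=\operatorname{sign}\langle\nu,w_n\rangle.\tag{12}$$

The vector $b=\nu/\|\nu\|_*$ satisfies $\langle b,x\rangle=1$ and $|b|\le1$. Given $y$, put $\lambda=1+\langle b,y\rangle$ and $y'=y-\langle b,y\rangle x$. Then $y'\perp\nu$, $|y'|\le3|y|$ and $x+y=\lambda\zeta+(\lambda\nu+y')$. Hence
$$\|x+y\|^2\le\lambda^2+|y'|^2\le1+2\langle b,y\rangle+10|y|^2 .$$
In particular the norm is uniformly smooth.

Define $j(rx)=rb$ for $r\ge0$, so that $\|j(z)\|_*=\|z\|$. By homogeneity,
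$$\tfrac12\|z+y\|^2\le\tfrac12\|z\|^2+\langle j(z),y\rangle+5|y|^2\qquad(z,y\in H).\tag{13}$$
Thus $5|\cdot|^2-\frac12\|\cdot\|^2$ is convex. So $\frac12\|\cdot\|^2\in\mathcal C_{10}$, and its gradient $j$ is continuous.

### 5.2. A connected set of continuity points

Let $C$ be a Chebyshev set for this norm, with distance function $d$ and metric projection $P$. Note that $C$ is closed. Put
$$f(x)=5|x|^2-\tfrac12d(x)^2,\qquad g(x)=10x-j(x-Px).$$
By (13), $f(x+y)\ge f(x)+\langle g(x),y\rangle$. So $f$ is continuous and convex, and $g(x)\in\partial f(x)$. Let $G$ be the set where $f$ is Gâteaux differentiable. It contains a dense $G_\delta$ set.

**Lemma 6.** *If $x_k\to x$ and $g(x_k)$ converges in norm, then $Px_k\to Px$ and $g(x_k)\to g(x)$. Moreover, $P$ is continuous at every point of $G$.*

*Proof.* Put $z_k=x_k-Px_k$. If $x\in C$, then $z_k\to0$ and the first assertion is clear.

Otherwise $j(z_k)$ converges to a nonzero vector. By (11),
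$$z_k\in d(x_k)\Big(\frac{j(z_k)}{|j(z_k)|}+Z\Big),$$
so $(Px_k)$ is relatively compact. Every cluster point is a nearest point to $x$. Hence $Px_k\to Px$, and continuity of $j$ gives $g(x_k)\to g(x)$.

Now let $x_k\to x\in G$. Then $g(x_k)\to g(x)$ weakly, so $j(z_k)\to j(x-Px)$ weakly. Also $\|j(z_k)\|_*=d(x_k)\to\|j(x-Px)\|_*$. The sum in (10) is weakly sequentially continuous, so $|j(z_k)|\to|j(x-Px)|$. The convergence is therefore in norm, and the first assertion applies. ∎

**Lemma 7.** *For every open convex $W\subset H$, the set $G\cap W$ is connected.*

*Proof.* For $|u|=1$ and $\alpha<\alpha'$ let
$$F=F(u,\alpha,\alpha')=\{x:-f'(x;-u)\le\alpha,\ f'(x;u)\ge\alpha'\}.$$
This set is closed, because directional derivatives of $f$ are upper semicontinuous in $x$. By convexity, it meets each line parallel to $u$ at most once. Countably many of these sets cover $H\setminus G$: take $\alpha,\alpha'$ rational and $u$ in a countable dense set. Let $\pi$ be the orthogonal projection onto $u^\perp$.

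**Step 1: $\pi(F)$ has empty interior in $u^\perp$.** Suppose it contains an open ball $V$. Put $\beta=(\alpha+\alpha')/2$ and
$$m(y)=\inf_t\big(f(y+tu)-\beta t\big)\qquad(y\in V).$$
The infimum is attained at the point of $F$ above $y$. The function $m$ is finite, convex and at most $f$, so it is continuous. Choose $y\in V$ where $m$ is Fréchet differentiable, and let $x\in F$ satisfy $\pi x=y$.

The vectors $g_k^\pm=g(x\pm u/k)$ are bounded. They are $\delta_k$-subgradients of $f$ at $x$, with $\delta_k\to0$. Their slopes $\langle g_k^\pm,u\rangle$ are monotone in $k$ and satisfy
$$\langle g_k^-,u\rangle\le\alpha<\alpha'\le\langle g_k^+,u\rangle.\tag{14}$$
Choose $\lambda_{kl}\in(0,1)$ so that
$$\xi_{kl}=\lambda_{kl}g_k^++(1-\lambda_{kl})g_l^--\beta u\in u^\perp .$$
Then $\lambda_{kl}\to\lambda\in(0,1)$ as $k,l\to\infty$. The vector $\xi_{kl}$ is a $\max(\delta_k,\delta_l)$-subgradient of $m$ at $y$, so $\xi_{kl}\to\nabla m(y)$ in norm.

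Thus $\lambda g_k^++(1-\lambda)g_l^-$ converges as $k$ and $l$ tend to infinity independently. Both $(g_k^+)$ and $(g_l^-)$ are therefore Cauchy. By Lemma 6 both converge to $g(x)$, contradicting (14).

**Step 2: connectedness.** Suppose $G\cap W$ is the disjoint union of nonempty relatively closed sets $G_1$ and $G_2$. Their closures cover the connected set $W$. So $\Gamma=W\cap\overline{G_1}\cap\overline{G_2}$ is nonempty, and it is disjoint from $G$.

By Baire's theorem applied to $\Gamma$, there are an open ball $W'\subset W$ centred at a point of $\Gamma$ and a set $F=F(u,\alpha,\alpha')$ with $\Gamma\cap W'\subset F$. The set $W'\setminus\Gamma$ is the disjoint union of the nonempty open sets $O_1=W'\setminus\overline{G_2}$ and $O_2=W'\setminus\overline{G_1}$.

Each line parallel to $u$ meets $F$ at most once, so $\pi(O_1)\cup\pi(O_2)=\pi(W')$. Since $\pi(W')$ is connected, the open set $\pi(O_1)\cap\pi(O_2)$ is nonempty. Every line above this set meets both $O_1$ and $O_2$, and hence meets $\Gamma\cap W'\subset F$. This contradicts Step 1. ∎

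### 5.3. Convexity of $C$

Suppose $C$ is not convex. Then there is a compact segment disjoint from $C$ on which $d$ is larger at some interior point than at both ends. After a small perturbation, the segment is parallel to some $w=w_n$. For $x\notin C$ put
$$s(x)=a_n\Big(\frac{x-Px}{d(x)}\Big)\in[-1,1].$$
By Lemma 6, $s$ is continuous at every point of $G\setminus C$.

**Step 1: a sliding identity.** Let $y$ and $y+tw$ lie outside $C$. Suppose that $|s|\le\frac12$ and $d\ge2|t|$ at both points. We claim that
$$s(y+tw)=s(y)+t/d(y).\tag{15}$$

Adding $tw/d(y)$ to the decomposition (11) of $(y-Py)/d(y)$ changes the coefficient of $w$ to $s(y)+t/d(y)$, which is still in $[-1,1]$. Hence
$$d(y+tw)\le\|y+tw-Py\|\le d(y).$$
By symmetry, $d(y+tw)=d(y)$. Since $C$ is Chebyshev, $P(y+tw)=Py$. Uniqueness in (11) now gives (15).

**Step 2: $s$ drops from $1$ to $-1$.** The restriction of $d$ to our segment is Lipschitz. It therefore has positive derivative in the direction $w$ at some point $x$, and negative derivative at a later point $x+\ell w$, with $\ell>0$.

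Since $f'(x;w)=-f'(x;-w)$, upper semicontinuity of directional derivatives shows that $\langle g(y),w\rangle\to f'(x;w)$ as $y\to x$. Hence $\langle j(y-Py),w\rangle>0$ for $y$ near $x$. By (12), $s=1$ near $x$. In the same way, $s=-1$ near $x+\ell w$.

Choose $r>0$ and an open convex neighbourhood $W$ of $[x,x+\ell w]$ on which $d>r$. Choose an integer $k\ge1$ with $\tau=\ell/k\le r/2$. Since $G$ is residual, we may move $x$ slightly so that all the points $x_i=x+i\tau w$, $0\le i\le k$, lie in $G\cap W$, while still $s(x_0)=1$ and $s(x_k)=-1$.

Pick $\theta\in(-\frac12,\frac12)$ different from all the $s(x_i)$. For some $i$ we have $s(x_i)>\theta>s(x_{i+1})$. Pick $\theta'$ with $\theta<\theta'<\min(s(x_i),\frac12)$.

**Step 3: the contradiction.** Take an open ball $U\subset W$ about $x_i$ such that $U+\tau w\subset W$ and $s<\theta$ on $U+\tau w$. By Lemma 7, applied to the open convex set $U+[0,\tau]w$, this set contains a point $y\in G$ with $s(y)=\theta'$. There is $\tau'\in[0,\tau]$ with $y+\tau'w\in U+\tau w$.

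Now take an open ball $U'\subset W$ about $y$ such that $\theta<s<\frac12$ on $U'$ and $U'+\tau'w\subset U+\tau w$. The open convex set $U'+[0,\tau']w\subset W$ contains points of $G$ with $s>\theta$ and points of $G$ with $s<\theta$. By Lemma 7 again, there are $y'\in U'$ and $t\in[0,\tau']$ with $s(y'+tw)=\theta$.

The identity (15) applies to $y'$ and $t$, and gives
$$\theta=s(y'+tw)=s(y')+t/d(y')\ge s(y')>\theta .$$
This contradiction shows that $C$ is convex. ∎
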